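# Simulated annealing stays at the threshold energy of the spherical p-spin model for an exponentially long time

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We study the Langevin dynamics of the spherical p-spin model, p ≥ 3, started from the uniform law and cooled slowly. We prove that its energy follows the curve predicted by Cugliandolo and Kurchan at all times up to $e^{aN}$, and we compute its relative entropy with respect to the Gibbs measure. As a consequence, slow annealing needs an exponential time to cross the threshold energy, and to reach equilibrium at any temperature below the dynamical one. The threshold was previously known to bound the energy only on time intervals that do not grow with N.*

**Key words:** Simulated annealing, Langevin dynamics, Spin glasses, Threshold energy, Dynamical phase transition.

**AMS classification numbers:** 60K35, 82B44, 82C44, 82D30.

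## I. Introduction

How long does a glassy Markov process need to reach equilibrium when it starts from the uniform law? Mathieu and Picco [MP] asked this for the Random Energy Model. They observed that the spectral gap, which describes the worst starting point, shows no dynamical phase transition, and they proposed to look for one in the time to equilibrium from the uniform law. They bounded this time from above and conjectured the matching lower bound.

Such lower bounds are delicate when the energies are correlated. A bottleneck shows that some initial laws are slow, but it does not prevent the process from falling directly into the right valleys. We prove a lower bound of this kind, at the exact threshold, for the standard model of the dynamical glass transition.

On $\mathbb R^N$ write $\langle x,y\rangle=x\cdot y/N$ and $\|x\|^2=\langle x,x\rangle$. Let $\eta$ be the uniform law on $S_N=\{\|x\|=1\}$. Fix $p\ge3$ and let
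$$H(x)=N^{-(p-1)/2}\sum G_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},$$
where the coefficients are independent standard Gaussian variables, of joint law $\mathbb Q$. The Gibbs measure is $\pi_\beta\propto e^{\beta H}\eta$. A *schedule of speed $v$* is a deterministic Lipschitz function with $\beta_0=0$ and $0\le\dot\beta_t\le v$. It may depend on $N$ and may stay constant for any length of time. Simulated annealing is the diffusion
$$dX_t=\Big(\beta_t\nabla_SH(X_t)-\tfrac{N-1}{N}X_t\Big)dt+\sqrt2\,P^\perp_{X_t}dB_t,\qquad X_0\sim\eta, \tag{1.1}$$
where $P_x^\perp$ projects on $x^\perp$ and $\nabla_S=P_x^\perp\nabla$.

The mean field theory of [CHS, CK] lets $N\to\infty$ before $t\to\infty$. It predicts the energy per site
$$E_{\rm th}(\beta)=\beta+\frac1{p\beta}\min_{0\le c<1}\Big(\frac c{1-c}-p\beta^2c^{p-1}\Big). \tag{1.2}$$
This is the equilibrium energy only for $\beta\le\beta_d$, and it tends to $E_\infty$ as $\beta\to\infty$, where
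$$\beta_d^2=\frac{(p-1)^{p-1}}{p(p-2)^{p-2}},\qquad E_\infty=2\sqrt{\frac{p-1}p}.$$

Let us recall what is known. The mean field equations were proved on bounded time intervals in [BDG]. At a fixed low temperature, Sellke [Se] proved that $H(X_t)/N\ge E_\infty-\delta$ from a bounded time up to an exponential time. He also proved that, with high probability,
$$\sup_{t\le T}H(X_t)/N\le E_\infty\qquad\text{for $T$ independent of $N$.} \tag{1.3}$$
The bound (1.3) rests on the hardness theorem of Huang and Sellke for Lipschitz algorithms [HS1]. The available Lipschitz constant grows exponentially with $T$, so this method gives nothing at polynomial times. Gamarnik, Jagannath and Wein [GJW] conjectured that Langevin dynamics needs an exponential time to get close to the maximum of $H$. The exponential lower bounds of [BJ, AMS2] concern the worst initial law or the equilibrium one. On the positive side, annealing samples $\pi_\beta$ in polynomial time on a part of the interval $\beta<\beta_d$ [HMRW].

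Here we prove that, for bounded schedules of speed $v_N\to0$ and for any $T_N=e^{o(N)}$,
$$\sup_{t\le T_N}\big|H(X_t)/N-E_{\rm th}(\beta_t)\big|\to0\quad\text{in probability.} \tag{1.4}$$
Thus all cooling times between a large constant and $e^{aN}$ give nearly the same energy. For slow cooling, this proves the conjecture of [GJW] with the sharp level $E_\infty$. It also shows that the time to equilibrium from the uniform law is exponential for every $\beta>\beta_d$.

We expect (1.4) to hold also after a sudden quench, once a bounded time has elapsed. We do not prove this, and we do not treat mixed models.

The proof has three ingredients.

1. Slow cooling keeps the full entropy of the threshold states, as in the iso-complexity picture of [MRT]. So whenever the process is near the threshold, however late, it sees the environment of a typical threshold state.
2. Strictly above the threshold, a trajectory of subexponential duration can be reproduced with a bounded number of evaluations of $\nabla H$.
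3. From a typical threshold state, such a computation exceeds $E_\infty+\delta$ with exponentially small probability, at a rate that does not depend on the number of evaluations.

Part II describes the laws that are almost stationary for the dynamics, and part III applies this description to (1.1). Part IV states the theorem and deduces it from two propositions. Part V studies the medium as the process explores it. Part VI contains the static estimates.

## II. Local equilibria

Fix $\bar\beta>\beta_d$. All inverse temperatures are at most $\bar\beta$, and $K$ denotes constants independent of $N$. We write $D$ for relative entropy, $\gamma$ for the standard Gaussian law on $\mathbb R^N$, $Z$ for independent standard Gaussian variables or vectors, and $\hat x=x/\|x\|$. Limits of random quantities are in probability, and "w.h.p." means with probability tending to 1. Let $\bar H$ be $H$ times a smooth cutoff in $\|x\|$, equal to 1 for $\|x\|\le5$.

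With $\zeta(c)=\beta^2c^p$, set
$$g(c)=\frac c{1-c}-\zeta'(c),\qquad \lambda(c)=\frac1{1-c}+(1-c)\zeta''(c),$$
$$\Theta(c)=\zeta(1)-\zeta(c)-(1-c)\zeta'(c),\qquad \mathcal T(c)=\tfrac12\log(1-c)+\tfrac12\Theta(c).$$
Let $\chi(c)=(1-c)\sqrt{\zeta''(c)}$, so that $g'=(1-\chi^2)/(1-c)^2$. For $\beta\ge\beta_d$, let $q=q_\beta\ge\frac{p-2}{p-1}$ be the largest root of $\chi=1$. Then $g$ increases on $[q,1)$, and $q$ is its only minimum point when $\beta>\beta_d$.

The free energy of a law $\nu$ on $\mathbb R^N$ is $\Phi_\beta(\nu)=[\beta\nu(\bar H)-D(\nu|\gamma)]/N$. For a law on $S_N$ we replace $\gamma$ by $\eta$. The following lemma is proved in part VI.

**Lemma 2.1.** *There are events $\Omega_N$ with $\mathbb Q(\Omega_N)\to1$ such that every sequence $H\in\Omega_N$ has the following properties.*

*(H1) $|\nabla^jH(x)|_{\rm op}\le KN^{1-j/2}\|x\|^{p-j}$ for $0\le j\le3$.*

*(H2) For each $k$, uniformly in $\|x_1\|,\dots,\|x_k\|\le5$,*
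$$\frac1N{\rm tr}\prod_{i=1}^k\beta\nabla^2H(x_i)=\sum_{P}\prod_{\{i,j\}\in P}\zeta''(\langle x_i,x_j\rangle)+o(1),$$
*where $P$ runs over the non-crossing pairings of $\{1,\dots,k\}$.*

*(H3) Let $c\in[\frac12,1)$ and $\|m\|^2\to c$. Suppose that independent $X,X'$ of law $\nu$ satisfy $\|X\|\to1$, $\langle X,m\rangle\to c$ and $\langle X,X'\rangle\to c$. Then $\Phi_\beta(\nu)\le\beta H(m)/N+\mathcal T(c)+o(1)$.*

In this part a sequence $H\in\Omega_N$ is fixed. Given a field $y$ with $\|y\|=O(1)$ and a multiplier $\mu\in\mathbb R$, let $V(x)=\beta\bar H(x)+y\cdot x$ and $b(x)=\nabla V(x)-\mu x$. A sequence of densities $\nu$ on $\mathbb R^N$ is a *local equilibrium* if, for $X\sim\nu$,
$$\mathcal J(\nu)=\mathbb E\|\nabla\log\nu(X)-b(X)\|^2+\mathbb E(\|X\|^2-1)^2\to0 .$$
This is a version of the locally stationary laws of [LMRRW]. The law $\nu$ may depend on $H$ in any way.

We use two remarks repeatedly. First, suppose that a quantity tends to 0 along every local equilibrium. By a subsequence argument it does so uniformly, and hence in probability for random laws with $\mathcal J\to0$ in probability. Second, let $\psi$ be a Lipschitz map and $\nu_\omega$ the law of $X$ given $\omega=\psi(X)+Z$. Its score is $\nabla\log\nu+\nabla\psi^T(\omega-\psi)$, so
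$$\mathbb E\,\mathcal J(\nu_\omega)=\mathcal J(\nu)+N^{-1}\mathbb E|\nabla\psi(X)|_{\rm HS}^2. \tag{2.1}$$

Let $X_u$ solve $dX_u=b(X_u)du+\sqrt2\,dB_u$ with $X_0=X$, and let $f_u(x)=\mathbb E[X_u|X_0=x]$.

**Theorem 2.2.** *Let $\nu$ be a local equilibrium with mean $m$.*

*(i) The system*
$$C'=-R,\qquad R'(u)=-\mu R(u)+\int_0^u\zeta''(C(v))R(v)R(u-v)\,dv,\qquad C(0)=R(0)=1, \tag{2.2}$$
*has a unique solution, and $C$ decreases to some $c\in[0,1)$. Moreover*
$$\mu=1+\zeta'(1)+g(c),\qquad g\ge g(c)\ \text{on }[c,1),\qquad\limsup\|m\|^2\le c. \tag{2.3}$$
*We call $\nu$ pure if $\|m\|^2\to c$.*

*(ii) There is a random variable $\omega$ such that the law of $X$ given $\omega$ is a pure local equilibrium.*

*(iii) Let $\nu$ be pure. Then $\langle w,X-m\rangle\to0$ for deterministic $w$ with $\|w\|=O(1)$, and $\|f_u(X)-m\|^2\to C(2u)-c$. Moreover*
$$\frac{\mathbb EV(X)-V(m)}N\to\Theta(c),\qquad\|\nabla V(m)-\lambda(c)m\|\to0. \tag{2.4}$$

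The system (2.2) is that of [CHS], and (2.4) are the TAP equations. That small dissipation forces $R=-C'$ goes back to [CDK]. The expansion of $R$ in non-crossing pairings appears in [GM].

**Proof.** *Step 1: integration by parts.* Let $J_u$ be the derivative of $X_u$ with respect to $X_0$. Then $|J_u|_{\rm op}\le e^{Ku}$ and $\nabla f_u=\mathbb E[J_u|X]$. For a smooth vector field $A$ of linear growth,
$$\big|\mathbb E[N^{-1}{\rm div}A+\langle A,b\rangle](X)\big|\le\mathcal J(\nu)^{1/2}(\mathbb E\|A(X)\|^2)^{1/2}. \tag{2.5}$$
Take $A(x)=N\nabla\mathbb E[\psi(X_u)|X_0=x]$ and integrate in $u$. Uniformly in 1-Lipschitz $\psi$, this gives
$$\mathbb E\psi(X_u)-\mathbb E\psi(X)\to0. \tag{2.6}$$
Next apply (2.5) to $(\nabla f_u)^TA$, where $\mathbb E\|A\|^2=O(1)$. This gives
$$\partial_u\mathbb E\langle A,f_u\rangle=-N^{-1}\mathbb E\,{\rm tr}(\nabla A\,\nabla f_u^T)+o(1). \tag{2.7}$$
Finally, $X_{v+u}-f_u(X_v)$ is a stochastic integral whose integrand has bounded operator norm. Its overlap with any bounded vector known at time $v$ therefore tends to 0.

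*Step 2: correlation and response.* Along a subsequence, $\mathbb E\langle X,f_u(X)\rangle$ and $N^{-1}\mathbb E\,{\rm tr}J_u$ converge locally uniformly, to $C(u)$ and $R(u)$. Take $A=f_v$ in (2.7). The right side is symmetric in $u,v$, so $\mathbb E\langle f_u,f_v\rangle\to C(u+v)$. The case $v=0$ gives $C'=-R$. The case $v=u$ shows that $C$ is nonnegative and nonincreasing. By (2.6),
$$\mathbb E\|f_u(X)-m\|^2=C(2u)-\|m\|^2+o(1). \tag{2.8}$$

*Step 3: the equation.* Assume for the moment that, for each $u$,
$$\langle X,f_u(X)\rangle\to C(u),\qquad\|f_u(X)\|^2\to C(2u). \tag{2.9}$$
By Step 1, $\langle X_u,X_v\rangle\to C(|u-v|)$. Expand $e^{\mu u}J_u$ in time-ordered products of the matrices $\nabla^2V(X_v)$. The series converges uniformly in $N$, and (H2) expresses $R$ as a sum over non-crossing pairings.

Let $x'$ be a random point with $\|x'\|\le5$ w.h.p. and $\langle x',X_v\rangle\to c'(v)$. In ${\rm tr}(\nabla^2V(x')J_u)$, the factor at $x'$ is paired with a factor at some time $v$. The remaining factors are then paired separately within $(0,v)$ and within $(v,u)$. Hence
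$$N^{-1}\mathbb E\,{\rm tr}(\nabla^2V(x')J_u)\to\int_0^u\zeta''(c'(v))R(v)R(u-v)\,dv. \tag{2.10}$$
With $x'=X_u$ we get (2.2). Uniqueness follows from Gronwall's lemma.

Integrating (2.2), with $\bar C=1-C$,
$$R(u)=1-\mu\bar C(u)+\int_0^u\zeta''(C(v))R(v)\bar C(u-v)\,dv .$$
As $u\to\infty$ the right side tends to $1-(1-c)(\mu-\zeta'(1)+\zeta'(c))$. This limit vanishes because $R$ is integrable, which gives $c<1$ and the first part of (2.3). The bound $\bar C(u-v)\le\bar C(u)$ gives $0\le R(u)\le\bar C(u)[g(C(u))-g(c)]$ for $u>0$, which is the second part. The third follows from (2.8).

*Step 4: proof of (2.9).* The left sides of (2.9), cut off outside a ball, are Lipschitz in $X$ uniformly in $N$. List them for rational $u$. Let $\psi$ consist of the first $n_N$ of them, multiplied by $N^{1/4}$, where $n_N\to\infty$ slowly. By (2.1) the conditional laws are local equilibria with the same $\mu$. Under these laws each listed function has vanishing variance, so Step 3 applies to them. Uniqueness in (2.2) now gives (2.9).

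*Step 5: proof of (ii).* By (2.7), $2N^{-1}\int_0^u\mathbb E|\nabla f_v|^2_{\rm HS}\,dv\le1+o(1)$. We can therefore choose $u_N\to\infty$ slowly, and then $a_N\to\infty$, such that
$$a_N^2N^{-1}\mathbb E|\nabla f_{u_N}|_{\rm HS}^2\to0,\qquad \mathbb E\|X-f_{u_N}(X)\|^2\to1-c.$$
Let $\omega=a_Nf_{u_N}(X)+Z$ and $M=\mathbb E[X|\omega]$. By (2.1) and (2.3), $\|M\|^2\le c+o(1)$. On the other hand, $\mathbb E\|X-M\|^2\le\mathbb E\|X-\omega/a_N\|^2\to1-c$. So $\|M\|^2\to c$.

*Step 6: proof of (iii).* By Step 1 and (2.8), $\mathbb E|\langle w,X_v-m\rangle|\le\|w\|(C(2u)-c)^{1/2}+o(1)$ for all $u,v$. This gives the first claim and, with (2.9), the second.

Let $m'$ be deterministic, with $\|m'\|\le2$ and $\langle m',m\rangle\to a$. For $s\in[0,1]$ let $A(x)=\nabla V(m'+s(x-m))$. Combine (2.7), (2.8) and (2.10), with $c'(v)=a+s(C(v)-c)$, and let $u\to\infty$:
$$\mathbb E\langle A,X-m\rangle\to s(1-c)\int_0^\infty\zeta''(c'(v))R(v)\,dv=(1-c)\big[\zeta'(a+s(1-c))-\zeta'(a)\big].$$
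Integration in $s$ gives
$$N^{-1}\big[\mathbb EV(m'+X-m)-V(m')\big]\to\zeta(a+1-c)-\zeta(a)-(1-c)\zeta'(a).$$
At $m'=m$ this is the first part of (2.4). Since $\nabla^2V$ is bounded, we may differentiate in $m'$ at $m$:
$$\mathbb E\nabla V(X)=\nabla V(m)+[\zeta'(1)-\zeta'(c)-(1-c)\zeta''(c)]\,m+o(1).$$
By (2.5) with $A$ constant, the left side is $\mu m+o(1)$. With (2.3) this ends the proof. ∎

If $\beta>\beta_d$, then (2.3) forces $c\ge q$. In that case purity survives along Eldan's stochastic localization [El].

**Proposition 2.3.** *Let $\beta>\beta_d$ and let $\nu$ be pure, with $y=0$. Let $y_t=tX+W_t$, where $W$ is an independent Brownian motion. For each $t$, the law of $X$ given $y_t$ is a pure local equilibrium with field $y_t$ and multiplier $\mu+t$. Its mean satisfies $\|m_t\|^2\to c_t$, where $c_t\ge q$ and $g(c_t)=g(c)+t$.*

**Proof.** The conditional score is $\nabla\log\nu+y_t-tx$. So the conditional law is a local equilibrium, and $\|m_t\|^2\le c_t+o(1)$.

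The law of $y_t/\sqrt{t+t^2}$ is obtained from $\nu$ by the Ornstein–Uhlenbeck flow in a time at most $1/t$. The Fisher information of $\nu$ is $O(N)$. The I-MMSE formula [GSV] therefore gives
$$\frac{D(\nu|\gamma)}N\le\frac12\int_0^t\Big(\mathbb E\|m_s\|^2-\frac s{1+s}\Big)ds+\frac Kt+o(1).$$
On the other hand, (H3) and (2.4) give
$$\frac{D(\nu|\gamma)}N+o(1)\ge\Theta(c)-\mathcal T(c)=\frac12\int_0^\infty\Big(c_s-\frac s{1+s}\Big)ds,$$
where the equality comes from the substitution $ds=g'(c_s)dc_s$. Hence $c_s-\mathbb E\|m_s\|^2\to0$ in $L^1_{\rm loc}(ds)$. This holds at every $s$, because $\mathbb E\|m_s\|^2$ is nondecreasing and $c_s$ is continuous. ∎

## III. Applications to slow cooling

From now on we condition on $\Omega_N$. For a density $\rho$ on $S_N$, let $\mathcal I_\beta(\rho)=\int\|\nabla_S\log\rho-\beta\nabla_SH\|^2d\rho$. Given a random point $X\in S_N$, let $\rho^H$ be its law given $H$. We say that $X$ is *stationary at $\beta$* if $\mathbb E\,\mathcal I_\beta(\rho^H)\to0$. Replacing $\beta$ by a sequence that tends to $\beta$ does not affect this notion.

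Set $\Delta_\beta(x)=H(x)/N-E_{\rm th}(\beta)$. For $\beta\ge\beta_d$, define $c=c_\beta(x)\ge q$ by $g(c)=g(q)+p\beta\Delta_\beta(x)_+$, and let
$$\ell_\beta(x)=\frac{\lambda(c)}{\beta c^{(p-2)/2}}=\frac{pE_\infty}2\Big(\chi(c)+\frac1{\chi(c)}\Big).$$
This is a continuous function of $(\beta,\Delta)$. It equals $pE_\infty$ at $\Delta=0$ and increases strictly for $\Delta\ge0$.

Given a large constant $u$, we define the *centre* of $x$ and its *defect* by
$$\sigma_\beta(x)=c_\beta(x)^{-1/2}f_u(x),\qquad\varphi_\beta(x)=\big|\|\sigma_\beta(x)\|-1\big|+\|\nabla H(\sigma_\beta(x))-\ell_\beta(x)\sigma_\beta(x)\|.$$
Here $f_u$ is computed with $y=0$ and $\mu=1+p\beta H(x)/N$. Both maps are uniformly continuous in $(\beta,x)$, uniformly in $N$.

**Proposition 3.1.** *Let $X$ be stationary at $\beta$. Then $\Delta_\beta(X)_-\to0$.*

*Suppose $\beta>\beta_d$. There is a variable $\omega$ such that the law of $\tilde X=\|Z\|X$ given $(H,\omega)$ is a pure local equilibrium with $y=0$. Its mean $M$ satisfies*
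$$\|M\|^2-c_\beta(X)\to0,\qquad\|\nabla H(\hat M)-\ell_\beta(X)\hat M\|\to0 .$$
*Given $\beta_1>\beta_d$ and $\kappa>0$, one can choose $u=u(\beta_1,\kappa)$ such that, whenever $\beta\ge\beta_1$, w.h.p. $\|\sigma_\beta(X)-\hat M\|\le\kappa$ and $\varphi_\beta(X)\le\kappa/3$.*

**Proof.** Condition on $H$ and on the scalar $N^{-3/4}H(X)+Z$. As in (2.1), stationarity is preserved, and $H(X)/N$ becomes concentrated. If $\rho$ is the resulting law of $X$, the score of $\tilde X$ is $-x+\|x\|^{-1}\nabla_S\log\rho(\hat x)$. So $\tilde X$ is a local equilibrium with $\mu=1+p\beta H(X)/N+o(1)$.

For $\beta>0$ the first claim follows from (2.3). For $\beta=0$ it follows from (2.5) with $A=\nabla\bar H$ and from (H2). The claims on $M$ follow from Theorem 2.2 and the homogeneity of $H$.

For the last claim we need $C(2u)-c\to0$ uniformly in $(\beta,\mu)$. The parameters with $\beta\ge\beta_1$ and $|\mu|\le K$ that admit a local equilibrium form a compact set, by a diagonal argument. Both $C(2u)$ and $c$ are continuous on this set, so Dini's theorem applies. ∎

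Now consider (1.1) on $[0,T_N]$, with speed $v_N\to0$ and $T_N=e^{o(N)}$. Let $\rho_t$ be the law of $X_t$ given $H$. Write $\Delta_t=\Delta_{\beta_t}(X_t)$, $\mathcal I_t=\mathcal I_{\beta_t}(\rho_t)$ and $\Phi_t=\Phi_{\beta_t}(\rho_t)$. Then
$$\dot\Phi_t=\mathcal I_t+\dot\beta_t\,\rho_t(H)/N,\qquad\text{and so}\qquad\mathbb E\int_0^{T_N}\mathcal I_t\,dt\le K. \tag{3.1}$$

The bound in (3.1) remains true after conditioning on an event of probability $e^{-o(N)}$. Indeed, by Girsanov's theorem $B$ then acquires a drift $w_t$ with $\mathbb E\int\|w_t\|^2dt=o(1)$. The entropy formula for such diffusions [F] gives $\mathbb E\dot\Phi_t\ge\frac12\mathbb E\mathcal I_t-\mathbb E\|w_t\|^2-K\dot\beta_t$, while $\mathbb E\Phi_0\ge-o(1)$ and $\Phi_t\le K$.

For a small constant $h$, we call the intervals $[jh,(j+1)h]$ *cells*. By standard martingale bounds, with probability $1-e^{-N/K}$ the path oscillates by at most $K\sqrt h$ in every cell.

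Let $F_{\rm th}(\beta)=\int_0^\beta E_{\rm th}$. For $\beta\le\beta_d$ this is $\beta^2/2$. For $\beta\ge\beta_d$,
$$F_{\rm th}(\beta)=\Sigma+\beta q^{p/2}E_\infty+\mathcal T(q),\qquad\Sigma=\tfrac12\log(p-1)-\tfrac{p-2}p. \tag{3.2}$$
To check this, use $\chi(q)=1$. The derivative of the right side in $q$ vanishes, and its derivative in $\beta$ is $q^{p/2}E_\infty+\Theta(q)/\beta=E_{\rm th}(\beta)$. At $\beta_d$ we have $q=\frac{p-2}{p-1}$ and $\beta q^{p/2}E_\infty=\frac{2(p-2)}p$, so its value is $\beta_d^2/2$. The constant $\Sigma$ is the complexity of the critical points at the level $E_\infty$ [ABC].

**Lemma 3.2.** *We have $\mathbb E\int\dot\beta_t(\Delta_t)_-\,dt\to0$. There are events $W_N$ of probability tending to 1 such that, uniformly in $t$ and in sets $A$ depending on $H$,*
$$\mathbb P(W_N,\ X_t\in A\,|\,H)\le e^{-NF_{\rm th}(\beta_t)+o(N)}\int_Ae^{\beta_tH}d\eta. \tag{3.3}$$
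*For every $\varepsilon>0$ there is $\beta_2>\beta_d$ such that, w.h.p., $\Delta_t\le\varepsilon$ as long as $\beta_t\le\beta_2$.*

**Proof.** By Proposition 3.1 and compactness, for every $\theta>0$ and large $N$ we have $\rho((\Delta_\beta)_-)\le\theta+K_\theta\mathcal I_\beta(\rho)$ for all $\rho$ and $\beta$. The first claim follows from (3.1) and $v_N\to0$.

Let $W_N$ be the event that $\int\dot\beta_t(\Delta_t)_-\,dt\le\varepsilon_N$, where $\varepsilon_N\to0$ slowly. Then (3.3) follows from Jarzynski's identity [J], which is a case of the Feynman–Kac formula:
$$\mathbb E\big[e^{\int_0^t\dot\beta_sH(X_s)ds}\mathbf 1_A(X_t)\,\big|\,H\big]=\int_Ae^{\beta_tH}d\eta .$$
For $A=\{\Delta_\beta\ge\varepsilon/2\}$, the $\mathbb Q$-mean of this integral is at most $\exp\frac N2[\beta^2-(E_{\rm th}(\beta)+\varepsilon/2-\beta)_+^2]$. This is below $e^{N(F_{\rm th}(\beta)-\varepsilon^2/16)}$ for all $\beta$ up to some $\beta_2>\beta_d$. A union bound over the endpoints of small cells concludes. ∎

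**Lemma 3.3.** *Let $\varphi$ be either $(\Delta_\beta)_-$, or the defect $\varphi_\beta$ with $\beta\ge\beta_1$ and $u=u(\beta_1,\kappa)$. For small $h$, the expected number of cells in which $\varphi(X_t)$ exceeds $\kappa$ is at most $K\,\mathbb E\int\mathcal I_t\,dt+o(1)$.*

**Proof.** In such a cell the path stays in $A=\{\varphi\ge2\kappa/3\}$. It is therefore enough to show that $\rho(A)\le K\mathcal I_\beta(\rho)+e^{-N/K}$ for all $\rho$, $\beta$ and large $N$.

If this fails, there is a sequence with $\mathcal I_\beta(\rho)/\rho(A)\to0$ and $\rho(A)=e^{-o(N)}$. Let $\rho'\propto\rho\,e^{-a_NN{\rm dist}(\cdot,A)}$, where $a_N\to0$ slowly. Then $\mathcal I_\beta(\rho')\le2\mathcal I_\beta(\rho)/\rho(A)+2a_N^2\to0$, and $\rho'$ concentrates at distance $o(1)$ from $A$. This contradicts Proposition 3.1. ∎

## IV. Dynamical phase transition for the spherical model

Let $F(\beta)=\lim N^{-1}\log\int e^{\beta H}d\eta$. This limit exists, and it equals $\beta^2/2$ up to some $\beta_c>\beta_d$ ([T], [Ch]; see [AMS2]). Probabilities below refer to both the disorder and the dynamics. The main result of the paper is the following.

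**Theorem 4.1.** *Let $p\ge3$, $\bar\beta<\infty$ and $\delta>0$. There are $v,a>0$ and $N_0$ such that, for $N\ge N_0$ and every schedule of speed $v$ bounded by $\bar\beta$,*
$$\mathbb P\Big[\sup_{t\le e^{aN}}\big|H(X_t)/N-E_{\rm th}(\beta_t)\big|\le\delta\Big]\ge1-\delta. \tag{4.1}$$
*Moreover, for each $t\le e^{aN}$,*
$$\mathbb P\Big[\Big|\frac1N\log\frac{d\rho_t}{d\pi_{\beta_t}}(X_t)-(F-F_{\rm th})(\beta_t)\Big|\le\delta\Big]\ge1-\delta. \tag{4.2}$$

**Corollary 4.2.** *(i) With probability at least $1-\delta$, these schedules do not exceed the energy $E_\infty+\delta$ before time $e^{aN}$.*

*(ii) We have $F(\beta)>F_{\rm th}(\beta)$ exactly when $\beta>\beta_d$. For each such $\beta$ one can choose $v,a,N_0$ so that $\mathbb E\,d_{TV}(\rho_t,\pi_\beta)\ge1-\delta$ at every time $t\le e^{aN}$ with $\beta_t=\beta$.*

**Proof.** Since $\chi\le1$ on $[q,1]$, we have $\Theta(q)\le\int_q^1\sqrt{\zeta''}=\beta E_\infty(1-q^{p/2})$. So $E_{\rm th}\le E_\infty$, which gives (i).

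Proposition 3.1 applied to $\pi_\beta$ shows that $F-F_{\rm th}$ is nondecreasing. It vanishes up to $\beta_d$, and it increases strictly on $(\beta_d,\beta_c)$ because $E_{\rm th}(\beta)<\beta$ there. Now (ii) follows from (4.2). ∎

We need two propositions. Given $\varepsilon_1,r>0$, let
$$\mathcal C=\{x\in S_N:\ \|\nabla H(x)-\ell x\|\le r^4\text{ for some }\ell\ge p(E_\infty+\varepsilon_1)\}.$$
A *chain* is a finite sequence in $\mathcal C$ with steps of length at most $r/2$. The first proposition, proved in part VI, says that valleys above the threshold have bounded length.

**Proposition 4.3.** *For $r\le r_0(\varepsilon_1)$ there is $L$ with the following property. For large $N$, on $\Omega_N$ and outside an event of $\mathbb Q$-probability at most $e^{-N}$, any two points joined by a chain are joined by a chain of at most $L$ steps.*

The second proposition is proved in part V. It concerns a *cost*, which measures how unlikely it is to produce a random vector by a bounded number of evaluations of $\nabla H$. Throughout its statement, the underlying law may be conditioned on an event of probability $e^{-o(N)}$.

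**Proposition 4.4.** *Let $\theta\in(0,1)$. There are $\varepsilon>0$ and a cost $\mathfrak c(Y)\in[0,\infty]$, defined for sequences of random vectors and not increased by passing to a subsequence, with the following properties.*

*(a) If $\|Y\|\le1$, then $\limsup\mathbb EH(Y)/N\le E_\infty+\theta+2\sqrt{\mathfrak c(Y)}$.*

*(b) Let $X$ be stationary at $\beta>\beta_d$, with $\Delta_\beta(X)\le2\varepsilon$ w.h.p. and $\mathbb E\Phi_\beta(\rho^H)\to\Phi$. Then $\mathfrak c(\hat M)\le F_{\rm th}(\beta)-\Phi+\theta$.*

*(c) If $X$ is stationary at $\beta>\beta_d$, then $\mathfrak c(X)\le\mathfrak c(\hat M)$.*

*(d) If in addition $Y$ is joined to $\hat M$ by a chain w.h.p., and $r\le r_0(\varepsilon_1)$, then $\mathfrak c(\hat M)\le\mathfrak c(Y)$.*

*(e) For the process (1.1), $\mathfrak c(X_t)\le\mathfrak c(X_s)$ if $0\le t-s=O(1)$. Also $\mathfrak c(\hat\sigma_{\beta_t}(X_t))\le\mathfrak c(X_t)$ if $\|\sigma_{\beta_t}(X_t)\|\ge1/2$ w.h.p.*

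*(f) For each $L$, let $s^L=s_N^L$ be a time, defined for large $N$. Suppose that every diagonal sequence $(s^L_{N_L})$, $N_L\to\infty$, has a subsequence along which $X_{s^L}$ has cost at most $\mathfrak c$. Then $\inf_L\mathfrak c(X_{s^L+h})\le\mathfrak c$.*

**Proof of Theorem 4.1.** It suffices to prove convergence in probability along any sequence of schedules with $v_N\to0$ and $T_N=e^{o(N)}$. We may assume $v_N\ge1/N$. We prolong the schedule so that it reaches $\bar\beta$ and then stays there for a time $N$.

*Step 1: the constants.* We choose them in the following order.

- Take $\delta'>0$ such that $\Delta_\beta\ge\delta$ implies $\ell_\beta\ge p(E_\infty+\delta')$.
- Take $\theta$ with $\theta+2\sqrt{2\theta}<\delta'/2$, and $\varepsilon<\delta/4$ as in Proposition 4.4.
- Take $\beta_2<\bar\beta$ as in Lemma 3.2, and $\beta_1\in(\beta_d,\beta_2)$.
- Take $\varepsilon_1$ such that $\Delta_\beta\ge\varepsilon$ implies $\ell_\beta\ge p(E_\infty+\varepsilon_1)$.
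- Take $r$ small, then $\kappa\ll r^4$, then $u=u(\beta_1,\kappa)$, and finally $h$ small.

Call a time *good* if $\beta_t\ge\beta_1$ and $\varphi_{\beta_t}(X_t)\le\kappa$. Write $\hat\sigma_t=\hat\sigma_{\beta_t}(X_t)$. At a good time with $\Delta_t\ge\varepsilon$, we have $\hat\sigma_t\in\mathcal C$. We claim that
$$\text{w.h.p. there is no good time with }\Delta_t\ge\delta. \tag{4.3}$$

*Step 2: conditioning.* Suppose that (4.3) fails along a subsequence. Consider only the cells where $\beta_t\ge\beta_1$. Call such a cell *bad* if it contains a time that is not good, and *low* if it contains a time with $\Delta_t\le\varepsilon$. By Lemmas 3.2 and 3.3, there are a constant $n$ and an event of probability bounded below on which:

- $W_N$ holds, and $\Delta_t\le2\varepsilon$ throughout every low cell;
- there are at most $n$ bad cells;
- some cell endpoint $t_*$ has $\Delta_{t_*}>2\varepsilon$, $\|\sigma_{\beta_{t_*}}(X_{t_*})\|\ge\frac12$ and $H(\hat\sigma_{t_*})/N\ge E_\infty+\delta'/2$;
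- at least $(\beta_2-\beta_1)/(v_Nh)-2$ low cells precede $t_*$.

Let $\Lambda_N\to\infty$ slowly, so that $\Lambda_N\log T_N=o(N)$. Record $t_*$, the bad cells, and the last $\Lambda_N$ low cells before $t_*$. This record takes $e^{o(N)}$ values. We condition on the above event and on the most likely value of the record. The recorded times are now deterministic.

The bound (3.1) still holds. By (3.3), the pair $(H,X_t)$ has density at most $e^{\beta_tH-NF_{\rm th}(\beta_t)+o(N)}$ with respect to $\mathbb Q\otimes\eta$. Hence
$$\mathbb E\Phi_t\ge F_{\rm th}(\beta_t)-o(1)\quad\text{for all }t. \tag{4.4}$$

*Step 3: the entrance has small cost.* By (3.1), the last $L$ low cells before $t_*$ contain a time $s^L$ with $\mathbb E\mathcal I_{s^L}\le K/(Lh)$. Along a diagonal sequence on which $\beta_{s^L}$ converges, $X_{s^L}$ is stationary and $\Delta_{s^L}\le2\varepsilon$. By (4.4), (b) and (c), its cost is at most $\theta$. By (f), there is a fixed $L_0$ such that $t_0=s^{L_0}+h\le t_*$ satisfies $\mathfrak c(X_{t_0})\le2\theta$.

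*Step 4: the cost does not grow.* The interval $[t_0,t_*]$ meets at most $n+L_0$ bad or low cells. By (e), crossing one of them does not increase the cost.

Let $[t',t'']$ be one of the remaining intervals. We show that $\mathfrak c(X_{t''})\le\mathfrak c(X_{t'})$ along a subsequence. If $t''-t'$ stays bounded, this is (e). Otherwise we may assume that $t''-t'\to\infty$. Choose $s^L\in[t''-2L,t''-L]$ with $\mathbb E\mathcal I_{s^L}\le K/L$.

Along a diagonal subsequence, $X_{s^L}$ is stationary. The path $\hat\sigma_t$, $t'\le t\le s^L$, is continuous and stays in $\mathcal C$. By Proposition 3.1, it ends w.h.p. within $r/2$ of $\hat M\in\mathcal C$. By (c), (d) and (e),
$$\mathfrak c(X_{s^L})\le\mathfrak c(\hat M)\le\mathfrak c(\hat\sigma_{t'})\le\mathfrak c(X_{t'}).$$
Now (f) and (e) give $\mathfrak c(X_{t''})\le\mathfrak c(X_{t'})$.

After finitely many such steps we obtain $\mathfrak c(\hat\sigma_{t_*})\le2\theta$. By (a) this contradicts $H(\hat\sigma_{t_*})/N\ge E_\infty+\delta'/2$. So (4.3) holds.

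*Step 5: the dissipation vanishes.* We return to the unconditioned law. Choose a time $t_1$ in the second half of the final plateau with $\mathbb E\mathcal I_{t_1}\to0$. It is good w.h.p. by Proposition 3.1. Since (4.3) holds for every $\delta$, we get $\Delta_{t_1}\to0$. Costs are nonnegative, so (b), used for every $\theta$, gives $\limsup\mathbb E\Phi_{t_1}\le F_{\rm th}(\bar\beta)$. With (3.1) and Lemma 3.2, it follows that
$$\mathbb E\int_0^{t_1}\mathcal I_t\,dt\to0,\qquad\mathbb E\Phi_t\le F_{\rm th}(\beta_t)+o(1)\ \text{ uniformly in }t\le t_1 .$$
By Lemma 3.3, w.h.p. there is no bad cell before $t_1$, and no time with $\Delta_t<-\delta$. Together with (4.3) and Lemma 3.2, this proves (4.1).

Finally let $\psi=N^{-1}[\beta_tH-\log(d\rho_t/d\eta)](X_t)$. Jarzynski's identity gives $\psi\ge-K$. By (3.3), $\psi\ge F_{\rm th}(\beta_t)-o(1)$ w.h.p. Since $\mathbb E\psi=\mathbb E\Phi_t$, we get $\psi-F_{\rm th}(\beta_t)\to0$. This is (4.2). ∎

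## V. The medium as explored by the process

**The exploration.** List the multisets of $p-1$ positive integers by increasing maximum, as $\alpha_2,\alpha_4,\alpha_6,\dots$ Thus $\alpha_2=(1,\dots,1)$ and $\max\alpha_j<j$. Given vectors $z_1,z_3,z_5,\dots$, called *seeds*, we build vectors $e_1,e_2,\dots$ with $\langle e_i,e_j\rangle=\delta_{ij}$ by the Gram–Schmidt procedure. At an odd step $j$ we use $z_j$. At an even step we use $\nabla^pH[(e_i)_{i\in\alpha_j},\,\cdot\,]$.

Let $V_d={\rm span}(e_1,\dots,e_d)$. For each $d$ there is $d'$, independent of $N$, such that $\nabla H(x)$ and $\nabla^2H(x)x'$ lie in $V_{d'}$ whenever $x,x'\in V_d$.

For a multiset $\alpha$, let $a^\alpha$ be $\prod_{i\in\alpha}a_i$ times the square root of the multinomial coefficient of $\alpha$. Then $\sum_{|\alpha|=k}(a^\alpha)^2=|a|^{2k}$. Write
$$\frac1NH\Big(\sum_{i\le d}a_ie_i\Big)=\frac1{\sqrt N}\sum_{|\alpha|=p}G_\alpha a^\alpha .$$
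The next lemma is a tensor version of the tridiagonal model of [DE].

**Lemma 5.1.** *Let $P$ be the law under which $H\sim\mathbb Q$ and the seeds are independent standard Gaussian vectors. Under $P$ the $G_\alpha$ are independent. For even $j\le d$, $G_{\alpha_j\cup\{j\}}$ is a chi variable with $N-j+1$ degrees of freedom, and $G_{\alpha_j\cup\{l\}}=0$ for $l>j$. All the other $G_\alpha$ are standard Gaussian.*

**Proof.** View $H$ as a standard Gaussian symmetric tensor. An even step $j$ reveals its projection on the space of symmetric products of $(e_i)_{i\in\alpha_j}$ with a vector orthogonal to $V_{j-1}$. This space is determined by the past. It is orthogonal to the spaces revealed earlier, because the $\alpha_j$ are distinct. So, given the past, the projection is a standard Gaussian vector of dimension $N-j+1$, and $e_j$ is its direction. After step $d$, the unrevealed part of the tensor is still standard Gaussian. ∎

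Under $P$, the polynomial above is therefore close to $\mathsf H(a)=\sqrt p\sum_{j\ \rm even}a_ja^{\alpha_j}$.

To model a threshold state, fix a small $\tau\le\theta$ and set
$$\frac{dP_\tau}{dP}=e^{E_\infty H(e_1)-NE_\infty^2/2}\Big(\frac{\sqrt p}\tau\Big)^{N-1}\exp\Big[-\frac N2\Big(\frac1{\tau^2}-\frac1p\Big)\|\nabla_SH(e_1)\|^2\Big]. \tag{5.1}$$
This change of law shifts $G_{1\dots1}$, rescales $G_{1\dots12}$, and leaves the other coefficients unchanged. Under $P_\tau$ the polynomial is close to
$$\mathsf H_\tau(a)=E_\infty a_1^p+\tau a_2a_1^{p-1}+\sqrt p\sum_{j\ge4\ \rm even}a_ja^{\alpha_j}.$$

Let $\Gamma$ be the difference between the polynomial and $\mathsf H_\tau$, and $|\Gamma|$ the Euclidean norm of its coefficients. Gaussian concentration gives $P_\tau(e^{N|\Gamma|^2/4})\le K_d$. So, under any law of relative entropy at most $\mathfrak cN$ with respect to $P_\tau$,
$$\mathbb E|\Gamma|^2\le4\mathfrak c+o(1). \tag{5.2}$$
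The same holds for $P$ and $\mathsf H$. The main term in (5.2) does not depend on $d$.

**The cost.** Let $\mathcal Y$ be a finite family of random vectors, with norms bounded in probability. Its cost is the infimum of the numbers $\mathfrak c$ with the following property. For every $\theta'>0$ there is $d$ such that, for all large $N$, one can couple $(H,\mathcal Y)$ with seeds $z$ so that:

- $D({\rm law}(H,z)\,|\,P_\tau)\le\mathfrak cN$;
- with probability at least $1-\theta'$, every member of $\mathcal Y$ is within $\theta'$ of $V_d$.

Three rules follow from this definition.

(R1) We may add to $\mathcal Y$, at no cost, linear combinations of its members with bounded random coefficients. We may also add $\nabla H(Y)$ and $\nabla^2H(Y)Y'$ for $Y,Y'\in\mathcal Y$.

(R2) Suppose that the law of $z$ given $(H,\mathcal Y)$ has mean relative entropy at most $\kappa N$ with respect to $\gamma$. Then adding $z$ costs at most $\kappa$. Indeed, draw the old seeds independently of $z$ given $(H,\mathcal Y)$, and put $z$ at an unused odd step.

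(R3) A family that can be approximated to any accuracy by families of cost at most $\mathfrak c$ has cost at most $\mathfrak c$.

**Proof of (a).** By (5.2) it suffices to show that $\mathsf H_\tau(a)\le E_\infty+\tau$ for $|a|\le1$. Let $s_j=\sum_{i\le j}a_i^2$, $w(s)=\sqrt{(p-1)s^{p-2}}$ and $w_j=w(s_{\max\alpha_j})$. The function $w$ increases, and $2\le\max\alpha_j<j$ for even $j\ge4$. Summing over these $j$,
$$\sum_jw_ja_j^2\le\int_{s_1}^1w,\qquad\sum_j\frac{(a^{\alpha_j})^2}{w_j}\le\sum_{i\ge2}\frac{s_i^{p-1}-s_{i-1}^{p-1}}{w(s_i)}\le\int_{s_1}^1w .$$
By the Cauchy–Schwarz inequality, the last term of $\mathsf H_\tau$ is at most $\sqrt p\int_{s_1}^1w=E_\infty(1-|a_1|^p)$. ∎

The next lemma is a Newton step. A noisy observation of the target supplies the nearly flat directions.

**Lemma 5.2.** *Let $r\le1$ and $\vartheta>0$. Let $x,x',w$ be random vectors and $\ell$ a bounded random scalar. Suppose that w.h.p.*
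$$\|x'\|\le2,\qquad\|x-x'\|\le r,\qquad\|\nabla H(x')-\ell x'-w\|\le r^2,$$
*and that $\nabla^2H(x')-\ell$ has at most $\vartheta N$ eigenvalues in $[-Kr,Kr]$. Then from $x$, $w$ and one seed of entropy at most $128\vartheta N$, boundedly many operations (R1) give a vector within $r/2$ of $x'$ w.h.p.*

**Proof.** Let $A=\nabla^2H(x)-\ell$ and $b=w-\nabla H(x)+\ell x$. By (H1), $\|b-A(x'-x)\|\le K_1r^2$. Let $s=8K_1r$. Take a continuous $\phi$ with values in $[0,1]$, equal to 1 on $[-s,s]$ and to 0 outside $[-2s,2s]$. If $K$ is large, $\phi(A)$ has rank at most $\vartheta N$.

The seed is $z=Z+t(x'-x)$ with $t=16\sqrt\vartheta/r$; we take $z=Z$ if $\|x'-x\|>r$. Its entropy given all the other variables is at most $128\vartheta N$. The vector
$$x+A^{-1}(1-\phi(A))\,b+\phi(A)z/t$$
is within $K_1r^2/s+2\sqrt\vartheta/t=r/4$ of $x'$ w.h.p. It remains to approximate the two continuous functions of $A$ by polynomials. ∎

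By (H2), the spectrum of $\nabla^2H(x')$ is asymptotically semicircular, with right edge $pE_\infty\|x'\|^{p-2}$. Suppose that $\frac12\le\|x'\|\le2$, that $\|\nabla H(x')-\ell x'-w\|\to0$, and that $\|x-x'\|\le r$ w.h.p. We iterate Lemma 5.2 with radii $r2^{-i}$ and use (R3). This gives a fourth rule.

(R4) Adding $x'$ to a family that contains $x$ and $w$ costs at most $Kr$. It costs nothing if $\ell$ exceeds the edge by at least $2Kr$.

Indeed, one may take $\vartheta$ proportional to the radius in the first case, and arbitrarily small in the second.

**Proof of (d).** By Proposition 4.3 the chain may be taken to have at most $L$ steps. A point within $r/2$ of one vertex is within $r$ of the next. We apply Lemma 5.2 at each vertex, with $w=0$. For $r$ small compared with $\varepsilon_1$, we may take $\vartheta$ arbitrarily small. At the last vertex we use (R4). ∎

**Proof of (c).** We follow the idea of algorithmic stochastic localization [AMS1, HMP]. Apply Proposition 2.3 to $\tilde X$ given $(H,\omega)$, so that $m_0=M$. Take times $0=t_0<t_1<\dots<t_k$.

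The process $y_t-\int_0^tm_s\,ds$ is a Brownian motion. So, given the past, the seed
$$\frac{y_{t_{j+1}}-y_{t_j}-(t_{j+1}-t_j)m_{t_j}}{\sqrt{t_{j+1}-t_j}}$$
has mean entropy at most $\frac N2\int_{t_j}^{t_{j+1}}\mathbb E\|m_s-m_{t_j}\|^2ds$. The sum of these entropies is at most $N$ times the mesh. This seed gives $y_{t_{j+1}}$ by (R1).

By Theorem 2.2(iii), $\|\beta\nabla H(m_t)+y_t-\lambda(c_t)m_t\|\to0$ and $\|m_{t_{j+1}}-m_{t_j}\|^2=c_{t_{j+1}}-c_{t_j}+o(1)$. We can therefore add $m_{t_{j+1}}$ by (R4). The first step costs little if $t_1$ is small. For $t\ge t_1$, $\chi(c_t)$ is bounded away from 1, so $\lambda(c_t)/\beta$ exceeds the edge by a fixed amount. The later steps are then free, provided that they are short enough.

Finally $\mathbb E\|\tilde X-m_{t_k}\|^2\le1/t_k$, and (R3) concludes. ∎

**Proof of (b).** Let $\tau=\varrho^3$. We write $\approx$ and $\lesssim$ for relations whose errors vanish when $N\to\infty$ and then $\varrho,\varepsilon\to0$, uniformly in $\beta$. Let $\ell=pH(\hat M)/N\approx pE_\infty$ and $A=\nabla^2H(\hat M)-\ell$. As first seed we take
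$$z=\hat M+\tau(A^2+\varrho^2)^{-1/2}Z .$$
Then $\|z-\hat M\|\le2\varrho^2$ w.h.p., and $H(\hat z)/N\approx E_\infty$. Taylor's formula gives $\mathbb E\|\nabla_SH(\hat z)\|^2\le\tau^2(1+K\varrho)+o(1)$. By (H2),
$$\frac1{2N}\log\det(A^2+\varrho^2)\approx\tfrac12\log(p(p-1))+\tfrac12 .$$

Let $NI$ be the mutual information of $\omega$ and $z$ given $H$. Since $z$ is Gaussian given $(H,\omega)$,
$$N^{-1}D({\rm law}(H,z)\,|\,P)\approx-\log\tau+\tfrac12\log(p(p-1))+\tfrac12-I .$$
With (5.1), this gives
$$N^{-1}D({\rm law}(H,z)\,|\,P_\tau)\lesssim\tfrac12\log(p-1)+1-\tfrac12E_\infty^2-I=\Sigma-I. \tag{5.3}$$

Let $\nu_z$ be the law of $\tilde X$ given $(H,z)$. The information $NI$ is at least the mutual information of $\tilde X$ and $z$ given $H$. Therefore $I\ge\Phi-\mathbb E\Phi_\beta(\nu_z)-o(1)$.

The law $\nu_z$ is a mixture of pure laws whose means are close to $m=\sqrt q\,\hat z$. By Theorem 2.2(iii), it satisfies the hypotheses of (H3) with $c=q$, up to errors that vanish with $\varrho$ and $\varepsilon$. A subsequence argument applied to (H3) gives
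$$\mathbb E\Phi_\beta(\nu_z)\lesssim\beta q^{p/2}E_\infty+\mathcal T(q).$$
By (3.2), we conclude that $\Sigma-I\lesssim F_{\rm th}(\beta)-\Phi$. Finally (R4) recovers $\hat M$ from $z$ at a cost $K\varrho^2$. We fix $\varrho$ and $\varepsilon$ so that the total error is below $\theta$. ∎

**Proof of (e) and (f).** On a bounded time interval, Gronwall's lemma shows that $X_t$ is within $o(1)$ of the solution of
$$dX'=\big[\beta_t\nabla\bar H(X')-(1+p\beta_t\bar H(X')/N)X'\big]dt+\sqrt2\,dB',\qquad X'_s=X_s. \tag{5.4}$$
Here $B'$ is the Brownian part of $B$ under the conditioned law. The drift in (5.4) is Lipschitz uniformly in $N$. Its Euler scheme thus reaches any accuracy in a bounded number of steps, and it uses only (R1) and standard Gaussian seeds. This proves the first part of (e). The second part follows in the same way, since $f_u(x)$ is approximated by an average of independent Euler runs.

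For (f), fix $\theta'>0$. Call $(L,N)$ *favourable* if there are seeds of entropy at most $(\mathfrak c+\theta')N$ such that $\mathbb E\,{\rm dist}(X_{s^L},V_L)^2\le\theta'$. If every $L$ had infinitely many unfavourable $N$, a diagonal sequence of these would contradict the hypothesis. So some $L$ is favourable for all large $N$.

Write $s=s^L$, and let $Y$ be the projection of $X_s$ on $V_L$. We draw the seeds independently of the path given $(H,X_s)$. On $[s,s+h]$ consider
$$Y_t=X'_t+\Big(1-\frac{t-s}h\Big)(Y-X_s).$$
This process starts at $Y$ and ends at $X'_{s+h}$. It solves (5.4) with $B'$ shifted by an adapted drift of norm at most $K_h\|Y-X_s\|$. By Girsanov's theorem, the shifted noise has entropy at most $K_h\theta'N$. Using its increments as seeds, we get $\mathfrak c(X_{s+h})\le\mathfrak c+\theta'+K_h\theta'$. ∎

## VI. Static estimates

The two uniform concentration arguments in the next proof are due to Subag [Su1, Su2].

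**Proof of Lemma 2.1.** Property (H1) is the standard bound on the injective norm of a Gaussian tensor. By a diagonal argument, it suffices to obtain (H2) and (H3) w.h.p. up to a fixed error.

For (H2), fix $x_1,\dots,x_k$. On the orthogonal complement of these points, the matrices $\beta\nabla^2H(x_i)$ are jointly GOE with covariances $\zeta''(\langle x_i,x_j\rangle)$. Wick's formula gives the stated limit. Now truncate the spectrum of each factor at the bound given by (H1). The normalized trace becomes a $K/N$-Lipschitz function of the disorder, so a fixed deviation has probability at most $e^{-N^2/K}$. A net of $e^{KN}$ tuples and (H1) give uniformity.

For (H3), fix $k$ and $m$, with $c=\|m\|^2$ in a compact subset of $(0,1)$. Let $B$ be the set of $(x_1,\dots,x_k)$ for which $\|x_i\|^2$, $\langle x_i,m\rangle$ and $\langle x_i,x_j\rangle$, $i\ne j$, are within $k^{-2}$ of $1$, $c$ and $c$. On $B$, the centred Gaussian variable
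$$U=\beta\sum_i\big[H(x_i)-H(m)-\nabla H(m)\cdot(x_i-m)\big]$$
has variance $N(k\Theta(c)+O(1))$. Also $\gamma^{\otimes k}(B)\le(1-c)^{kN/2}e^{KN}$. Apply Markov's inequality on a net of pairs $(m,\beta)$ of mesh $k^{-3}$, which has at most $k^{KN}$ points. W.h.p., at every point of the net,
$$\frac1{kN}\log\int_Be^U\,d\gamma^{\otimes k}\le\mathcal T(c)+\frac{K\log k}k .$$

On $B$ we have $\|\sum_i(x_i-m)\|\le K\sqrt k$, so the linear terms in $U$ total at most $KN\sqrt k$. Under the hypotheses of (H3), $\nu^{\otimes k}(B)\to1$ at the nearest net point. The Gibbs variational principle for $\nu^{\otimes k}$ now gives (H3) up to an error $K/\sqrt k$. ∎

For Proposition 4.3 we need to know that, above the threshold, approximate critical points of the explored landscape are localized. The next lemma is a deterministic counterpart of the argument of [HS2] that Lipschitz dynamics cannot find stable wells.

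**Lemma 6.1.** *Let $\Gamma$ be a homogeneous polynomial of degree $p$ on $\ell^2$ with $|\Gamma|<\infty$, and let $\kappa\le\kappa_0(\varepsilon_1)$. There is $n=n(\Gamma,\kappa)$ such that*
$$|a|\le1,\qquad\ell\ge p(E_\infty+\varepsilon_1),\qquad|\nabla(\mathsf H+\Gamma)(a)-\ell a|\le\kappa$$
*imply $\sum_{j>n}a_j^2\le(K\kappa/\varepsilon_1)^2$.*

**Proof.** Choose $n_0$ so that the coefficients of $\Gamma$ involving an index above $n_0$ have norm at most $\kappa$. Choose $n_0<n_1<\dots$ so that $\max\alpha_j>n_l$ for every even $j>n_{l+1}$. Since $\sum_j(a^{\alpha_j})^2\le1$, there is $l\le\kappa^{-2}$ such that the even $j\in(n_l,n_{l+1}]$ contribute at most $\kappa^2$ to this sum.

For $s\in[0,1]$ define weights $u_j\in[0,1]$. Set $u_j=0$ for $j\le n_l$, and $u_j=s$ for odd $j>n_l$. For even $j>n_l$, set
$$1-u_j=(1-s\mathbf 1_{j\le n_{l+1}})\prod_{i\in\alpha_j}(1-u_i).$$
Let $t^2=\sum u_ja_j^2$. As $s$ goes from 0 to 1, $t^2$ goes continuously from 0 to $\sum_{j>n_l}a_j^2$.

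Let $U_j$ and $Q_j$ be the first two elementary symmetric functions of $(u_i)_{i\in\alpha_j}$. Then
$$\max\Big(U_j-Q_j,\frac{U_j}{p-1}\Big)\le u_j\le U_j+\mathbf 1_{n_l<j\le n_{l+1}},$$
and hence $U_j^2\le u_j(U_j+(p-1)Q_j)$. By the multinomial formula,
$$\sum_j(a^{\alpha_j})^2U_j\le(p-1)t^2,\qquad\sum_j(a^{\alpha_j})^2Q_j\le Kt^4.$$

Test the approximate equation against the vector $(u_ja_j)$ and use the Cauchy–Schwarz inequality:
$$\ell t^2\le\sqrt p\sum_{j\ \rm even}|a_ja^{\alpha_j}|(u_j+U_j)+K\kappa t\le2\sqrt{p(p-1)}\,t^2+Kt^4+K\kappa t .$$
Since $2\sqrt{p(p-1)}=pE_\infty$, we get $\varepsilon_1t\le Kt^3+K\kappa$. For small $\kappa$ this excludes the value $t=2K\kappa/\varepsilon_1$. By continuity, $t$ is below this value at $s=1$. ∎

**Proof of Proposition 4.3.** Suppose the statement is false. Along a subsequence, with probability at least $e^{-N}$, we have $H\in\Omega_N$ and there is a shortest chain $x_0,\dots,x_{L_N}$ with $L_N\to\infty$. Since the chain is shortest, $\|x_i-x_j\|>r/2$ whenever $|i-j|\ge2$. We condition on this event, which costs at most $N$ in entropy.

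The seed $z_1=Z+r^{-3}x_0$ has entropy $O(N)$, and $r^3z_1$ is within $r^2$ of $x_0$ w.h.p. Given a point within $r^2$ of $x_{i-1}$, we apply Lemma 5.2 with $w=0$ and radii between $r$ and $r^2$. This gives a point within $r^2$ of $x_i$, using seeds of total entropy at most $2^{-i}N$.

Thus, w.h.p., $x_i$ is within $2r^2$ of a unit vector of $V_{d_i}$, where $d_i$ does not depend on $N$. Let $a(i)$ be the coordinates of this vector. The total entropy with respect to $P$ is at most $K_rN$, however many steps we take.

Pass to a subsequence along which the coefficients of $\Gamma$, the $a(i)$ and the multipliers $\ell_i$ converge jointly in law. By (5.2), the limit satisfies $|\Gamma|<\infty$ almost surely. Every $a(i)$ then satisfies the hypotheses of Lemma 6.1 with $\kappa=Kr^2$.

So all the $a(i)$ lie within $Kr^2/\varepsilon_1$ of a single finite-dimensional unit ball. But $|a(i)-a(j)|\ge r/2-4r^2$ whenever $|i-j|\ge2$. For $r$ small compared with $\varepsilon_1$, this contradicts the compactness of that ball. ∎
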